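\documentclass[12pt,leqno,fleqn]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Large Values in the Sphere Problem]{On Large Values of the Remainder in the Sphere Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P(R)$ be the number of points of $\Z^3$ in the ball of radius $R$ about the origin, less the volume of that ball. We prove that for every $\varepsilon>0$,
\[
P(R)=\Omega_\pm\bigl(R(\log R)^{1-\varepsilon}\bigr).
\]
The root mean square of $P$ has order $R(\log R)^{1/2}$, while a random model suggests the maximal order $R\log R$. The same lower bound holds for every rational ellipsoid. The earlier results, of Szeg\H{o} (1926) for negative values and Tsang (2000) for positive values, have the exponent $\frac12$. The proof tests $P$ against a short Riesz product, an idea taken from the work of Beck and of Bilyk and Lacey on the Small Ball Inequality.
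\end{abstract}

\maketitle

\section{The Sphere Problem and the Main Results}

Let $Q(y)=y^{\mathsf T}Sy$ be a positive definite quadratic form in three variables, with rational coefficients. Its \emph{lattice point remainder} is
\[
P_Q(R):=\#\{\nu\in\Z^3 : Q(\nu)\le R^2\}-\frac{4\pi}{3\sqrt{\det S}}\,R^3 .
\]
When $S$ is the identity we write $P(R)$, and to determine its size is the \emph{sphere problem}. One expects $P(R)=O(R^{1+\varepsilon})$. Chamizo and Iwaniec \cite{CI} obtained the exponent $\frac{29}{22}+\varepsilon$ and Heath-Brown \cite{HB2} the exponent $\frac{21}{16}+\varepsilon$; see also the recent preprint \cite{BK}.

This paper is about lower bounds. Write $f=\Omega_+(g)$ if $\limsup f/g>0$, write $f=\Omega_-(g)$ if $\liminf f/g<0$, and write $f=\Omega_\pm(g)$ if both hold.

\begin{theorem}[Szeg\H{o} \cite{Sz}, Tsang \cite{Ts}]\label{t.old}
We have $P(R)=\Omega_\pm\bigl(R(\log R)^{1/2}\bigr)$.
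\end{theorem}

The negative values are Szeg\H{o}'s and the positive ones are Tsang's. By a theorem of Jarn\'ik \cite{J}, the root mean square of $P$ on $[T,2T]$ has order $T(\log T)^{1/2}$. Thus Theorem~\ref{t.old} only exhibits values of average size. It leaves open whether $P(R)/(R\sqrt{\log R})$ is bounded.

In the plane, values far above the average have been known since Hardy; for the modern results see Soundararajan \cite{So} and Lamzouri \cite{L}. The difference between the two dimensions can be seen in the formal expansion
\begin{equation}\label{e.formal}
\frac{P(R)}R\approx-\frac1\pi\sum_{m\ge1}\frac{r_3(m)}m\cos(2\pi\sqrt m\,R),
\end{equation}
where $r_3(m)$ counts the representations of $m$ by three squares. The planar methods bring about $\log R$ terms of such a series into phase. In \eqref{e.formal} the $m$th coefficient is typically of size $m^{-1/2}$, so those terms add up to about $\sqrt{\log R}$, which is no more than the average. Roy, Sahoo and Vatwani \cite{RSV} have recently proved omega theorems for a general class of Riesz sums, with the sphere problem among the applications. We know of no earlier result in which the exponent $\frac12$ of Theorem~\ref{t.old} is increased.

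If the phases in \eqref{e.formal} behaved independently, the sum would be roughly Gaussian with variance of order $\log R$, and it would be sampled at $R^{O(1)}$ essentially different radii. This heuristic suggests the following.

\begin{conjecture}\label{c.main}
We have $P(R)=\Omega_\pm(R\log R)$, and this order is best possible.
\end{conjecture}

Our main result gives the lower bound with the conjectured exponent, up to a term that tends to zero.

\begin{theorem}\label{t.main}
For each $Q$ as above there is $H_0$ such that, for $T\ge H\ge H_0$, the interval $[T,T+H]$ contains radii $R_+$ and $R_-$ with
\[
\pm P_Q(R_\pm)\ge R_\pm\,(\log H)^{1-2/\log\log\log H}.
\]
In particular, $P_Q(R)=\Omega_\pm\bigl(R(\log R)^{1-\varepsilon}\bigr)$ for every $\varepsilon>0$.
\end{theorem}

So $P(R)/(R\sqrt{\log R})$ is unbounded in both directions. In spectral terms, the remainder in Weyl's law for the eigenvalues up to $\lambda$ on the torus $\mathbb R^3/\Z^3$ is $\Omega_\pm(\lambda^{1/2}(\log\lambda)^{1-\varepsilon})$. We do not reach $R\log R$ itself, and we prove nothing about the upper bound in Conjecture~\ref{c.main}.

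Theorem~\ref{t.main} comes from an inequality for cosine sums in which the signs of the coefficients play no role.

\begin{theorem}\label{t.cos}
Fix $A\ge1$ and $\delta>0$. Let $n\ge n_0(A,\delta)$ and $d\ge1$ be integers with $K:=2^{d+2}\le\log n$. Suppose that
\[
F(t)=\sum_{m=1}^{M}a_m\cos(2\pi\sqrt m\,t),\qquad M=2^{10n},
\]
has real coefficients which satisfy
\begin{gather}
|a_m|\le n^A m^{-1/2},\qquad 1\le m\le M,\label{e.upper}\\
\sum_{4^{j-1}<m\le4^j}a_m^2\ge\delta,\qquad n\le j\le2n.\label{e.lower}
\end{gather}
Then every interval of length $H\ge2^{12n2^K}$ contains points $t_+$ and $t_-$ with
\[
\pm F(t_\pm)\ge\tfrac1{500}\sqrt\delta\;n^{d/(d+1)}.
\]
\end{theorem}

The plan of the proof is borrowed from Beck \cite{Be} and from Bilyk and Lacey \cite{BL}. For sums of Haar functions in three variables, the latter authors beat the $L^2$ bound by a power of the number of scales. Their test function is a \emph{short} Riesz product, one with far fewer factors than there are scales. They control it by conditional expectation, and show that the off-diagonal terms which survive the conditioning are small. They call this last estimate the \emph{Beck gain}. Each of these steps has a counterpart below. Our factors are built from the signs of Haar coefficients, as in Hal\'asz \cite{Ha}.

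One step does not carry over. In \cite{BL} the gain is played against the Riesz product by H\"older's inequality, with an exponent that is a power of $n$. Moments of that order are not available for $F$, since so little is known about small sums of square roots. We replace this step by an iteration, given in \S\ref{s.iterate}. Each round removes a much longer run of factors than the round before, and only doubles the order of the moments needed. For a fixed $\varepsilon$, a bounded number of moments is enough.

We deduce Theorem~\ref{t.main} from Theorem~\ref{t.cos} in \S\ref{s.lattice}. The proof of Theorem~\ref{t.cos} occupies \S\S\ref{s.moments}--\ref{s.iterate}.

\section{The Average Bound and Random Signs}

\emph{Notation.} We set $e(x)=e^{2\pi ix}$. The relation $X\lesssim Y$ means $X\le CY$, where $C$ may depend on $Q$ in \S\ref{s.lattice} and is absolute elsewhere. Let $\mathcal D_j$ be the set of half-open dyadic subintervals of $[0,1)$ of length $2^{-j}$. The Haar function $h_I$ equals $-1$ on the left half of $I$, equals $1$ on the right half, and vanishes off $I$. The conditional expectation $\mathsf E_j$ replaces a function on $[0,1)$ by its averages over the intervals of $\mathcal D_j$.

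\smallskip

By \eqref{e.lower}, the mean square of $F$ over the line is $\frac12\sum a_m^2\ge\frac12\delta n$. So the exponent $\frac12$ is the one to compare with $d/(d+1)$ in Theorem~\ref{t.cos}.

No exponent greater than $1$ is possible there, as the argument of Salem and Zygmund \cite{SZ} shows. Take $a_m=\pm m^{-1/2}$ with independent random signs. For each $t$, Hoeffding's inequality bounds the probability that $|F(t)|>\lambda$ by $2\exp(-c\lambda^2/n)$. Since $|F'|\le2\pi M\le 2\pi H$, the maximum of $|F|$ on $[0,H]$ is determined up to $O(1)$ by $O(H^2)$ points. Hence some choice of signs has
\[
\max_{[0,H]}|F|\lesssim\sqrt{n\log H}.
\]
For fixed $d$ and $H=2^{12n2^K}$, the right side is $O(n)$.

\section{From Lattice Points to Cosine Sums}\label{s.lattice}

In the next two Lemmas we assume that $S^{-1}$ has integer entries. Put
\[
|\nu|_*=(\nu^{\mathsf T}S^{-1}\nu)^{1/2},\qquad r(m)=\#\{\nu\in\Z^3:|\nu|_*^2=m\}.
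\]
Both Lemmas are of a standard kind, and we include the proofs for completeness.

\begin{lemma}\label{l.r}
We have $r(m)\lesssim\sqrt m\,(\log2m)^4$. For all large $j$,
\[
\sum_{4^{j-1}<m\le4^j}r(m)^2m^{-2}\gtrsim1 .
\]
\end{lemma}

\begin{proof}
The shell $2^{j-1}<|\nu|_*\le2^j$ contains $\gtrsim8^j$ lattice points. The second claim follows from this by Cauchy--Schwarz.

For the first, complete squares. This gives positive integers $C_1,C_2,C_3$ and an injective linear map $\nu\mapsto(x,y,z)$ of $\Z^3$ into itself with $C_1|\nu|_*^2=x^2+C_2y^2+C_3z^2$. Put $N=C_1m$. For $1\le k\le N$, the number of solutions of $x^2+C_2y^2=k$ is at most six times the number of divisors of $k$, as one sees by counting ideals of norm $k$ in $\mathbb Q(\sqrt{-C_2})$. At least half of these divisors are at most $\sqrt N$. Summing over $z$, with $k=N-C_3z^2$, we get
\[
r(m)\lesssim\sqrt N\sum_{g\le\sqrt N}\frac{\varrho(g)}g,\qquad
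\varrho(g)=\#\{z\bmod g: C_3z^2\equiv N\bmod g\}.
\]

The function $\varrho$ is multiplicative. Let $z,z_0$ be roots modulo a prime power $p^a$, and write $p^{a'}=p^a/\gcd(C_3,p^a)$. Then $p^{a'}$ divides $(z-z_0)(z+z_0)$, so $z\equiv\pm z_0$ modulo $p^{\lceil a'/2\rceil}$. Thus $\varrho(p^a)p^{-a}\le2p^{-\lceil a'/2\rceil}$. The sum of these numbers over $a\ge1$ is at most $4/(p-1)$ when $p\nmid C_3$, and is $O(1)$ otherwise. Mertens' theorem finishes the proof.
\end{proof}

Fix an even function $\phi\ge0$ in $C_c^\infty(-1,1)$ with integral one, and set
\begin{equation}\label{e.am}
U=2^{2n+3},\qquad a_m=\frac{r(m)}m\,\widehat\phi(\sqrt m/U),\qquad
\widehat\phi(\xi)=\int\phi(s)e(-s\xi)\,ds .
\end{equation}
We have $|\widehat\phi|\le1$, and $\widehat\phi(\xi)\ge\cos(\pi/4)$ for $|\xi|\le\frac18$. By Lemma~\ref{l.r}, for large $n$ these coefficients satisfy \eqref{e.upper} with $A=5$, and \eqref{e.lower} with some $\delta=\delta(Q)>0$.

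\begin{lemma}\label{l.poisson}
Let $F$ be the sum in Theorem~\ref{t.cos} with the coefficients \eqref{e.am}. For $t\ge n\ge2$,
\begin{equation}\label{e.poisson}
\int\frac{P_Q(R)}R\,U\phi\bigl(U(R-t)\bigr)\,dR=-\frac{F(t)}{\pi\sqrt{\det S}}+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $w(R)=U\phi(U(R-t))/R$. The function $y\mapsto\int w(R)\mathbf 1_{\{Q(y)\le R^2\}}\,dR$ is constant near the origin, and lies in $C_c^\infty(\mathbb R^3)$. By Poisson summation and the formula for the Fourier transform of a ball, the left side of \eqref{e.poisson} equals
\[
\frac1{\sqrt{\det S}}\sum_{\nu\ne0}\int w(R)\Bigl[-\frac{R\cos(2\pi R|\nu|_*)}{\pi|\nu|_*^2}+\frac{\sin(2\pi R|\nu|_*)}{2\pi^2|\nu|_*^3}\Bigr]dR .
\]
The cosine terms with $|\nu|_*^2\le M$ give the main term. Since $|\widehat\phi(\xi)|\lesssim\xi^{-2}$, the other cosine terms contribute $O(U^2M^{-1/2})=O(1)$. Finally $\|w\|_1\lesssim1/t$ and $\|w'\|_1\lesssim U/t$, so the sine terms contribute at most a constant times
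\[
t^{-1}\sum_{\nu\ne0}|\nu|_*^{-3}\min(1,U/|\nu|_*)\lesssim n/t\le1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}, assuming Theorem~\ref{t.cos}]
Choose a positive integer $D$ so that $DS^{-1}$ has integer entries. The Lemmas apply to $Q/D$, and $P_Q(R)=P_{Q/D}(R/\sqrt D)$.

Write $L=\log\log H$. Let $d$ be the largest integer with $K=2^{d+2}\le\sqrt L$, and let $n=\lfloor2^{-K}(\log H)/12\rfloor$. Then $\log n=L-O(\sqrt L)$, so $K\le\log n$ when $H$ is large. The interval
\[
\bigl[\,T/\sqrt D+1,\ (T+H)/\sqrt D-1\,\bigr]
\]
lies to the right of $n$, and its length exceeds $H^{\log2}\ge2^{12n2^K}$. Apply Theorem~\ref{t.cos} on this interval. The left side of \eqref{e.poisson} is an average over $|R-t|\le1$, so we obtain $R_\pm\in[T,T+H]$ with
\[
\pm P_Q(R_\pm)\gtrsim R_\pm\,n^{d/(d+1)} .
\]
By the choice of $d$ we have $d+3>(\log L)/(2\log2)$. As $2\log2<\frac32$, this gives $1/(d+1)\le3/(2\log L)$ for large $H$. Therefore
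\[
\log n^{d/(d+1)}\ge L-\frac{3L}{2\log L}-O(\sqrt L).
\]
This exceeds $L-2L/\log L$ by an amount that tends to infinity, which absorbs the implied constant.
\end{proof}

\section{Moments and Cumulants}\label{s.moments}

From now on $F$ is as in Theorem~\ref{t.cos}, $n$ is large, and $\Lambda:=n^A$. Note that $\Lambda\ge n$ while $K\le\log n$.

Let $t_0$ be the midpoint of the given interval of length $H$. Let $W$ be a random variable with the Fej\'er density $(\sin\pi w)^2/(\pi w)^2$, and put
\[
\tau=t_0+\sqrt H\,W .
\]
We study the random function $x\mapsto F(\tau+x)$ on $[0,1)$. The symbol $\E$ denotes expectation, and integrals in $x$ are always written out. Since $\E\,e(\lambda W)=\max(0,1-|\lambda|)$, and the density is at most $(\pi w)^{-2}$,
\begin{gather}
\E\,e(\lambda\tau)=0\qquad\text{for }|\lambda|\ge H^{-1/2},\label{e.fejer}\\
\mathbb P\bigl(|\tau-t_0|>H/4\bigr)\le H^{-1/2}.\label{e.tail}
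\end{gather}

Let $\theta_s$, for squarefree $s\ge1$, be independent and uniform on $\mathbb R/\Z$. The comparison below is familiar from the planar theory; see Heath-Brown \cite{HB1}, and Hughes and Rudnick \cite{HR}, who use it to obtain Gaussian moments for thin annuli.

\begin{lemma}\label{l.model}
Write each $m\le M$ as $g^2s$ with $s$ squarefree. The expectation of a polynomial of degree at most $K$ in the variables $e(\pm\sqrt m\,\tau)$ is unchanged when each $e(\pm\sqrt m\,\tau)$ is replaced by $e(\pm g\theta_s)$.
\end{lemma}

\begin{proof}
A monomial has the form $e(\lambda\tau)$ with $\lambda=\sum_sk_s\sqrt s$ and $k_s\in\Z$. It is replaced by $e(\sum_sk_s\theta_s)$. If every $k_s$ is zero, both are equal to one.

Otherwise the second has mean zero, and $\lambda\ne0$ because the numbers $\sqrt s$ are linearly independent over $\mathbb Q$ \cite{Bes}. Now $\lambda$ is a sum of at most $K$ numbers $\pm\sqrt m$. It is an algebraic integer of degree at most $2^K$, and its conjugates have modulus at most $K\sqrt M\le2^{6n}$. Its norm is a nonzero integer, so $|\lambda|\ge2^{-6n2^K}\ge H^{-1/2}$. Apply \eqref{e.fejer}.
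\end{proof}

We recall the basic facts about cumulants \cite{LS}. For bounded random variables $X_1,\dots,X_p$,
\[
\kappa(X_1,\dots,X_p):=\sum_{\Pi}(-1)^{|\Pi|-1}(|\Pi|-1)!\prod_{B\in\Pi}\E\prod_{a\in B}X_a ,
\]
where $\Pi$ runs over the partitions of $\{1,\dots,p\}$. There are at most $p^p$ of these. The cumulant of a sum of independent random vectors is the sum of their cumulants, and
\begin{equation}\label{e.mc}
\E\,X_1\cdots X_p=\sum_\Pi\prod_{B\in\Pi}\kappa(X_a:a\in B).
\end{equation}
The definition and H\"older's inequality give
\begin{equation}\label{e.crude}
|\kappa(X_1,\dots,X_p)|\le p^{2p}\max_a\E|X_a|^p .
\end{equation}

\section{Definitions and a First Lemma for the Haar Coefficients}

For $n\le j\le2n$ define a random step function on $[0,1)$ by
\[
\alpha_j(x):=\frac1{|I|}\int_IF(\tau+y)h_I(y)\,dy,\qquad x\in I\in\mathcal D_j .
\]
If $x_I$ is the centre of $I$, integration gives
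\begin{gather*}
\alpha_j(x)=\sum_{m\le M}c_m\sin\bigl(2\pi\sqrt m\,(\tau+x_I)\bigr),\\
c_m=-a_m\,\omega(2^{-j}\sqrt m),\qquad\omega(u)=\frac{1-\cos\pi u}{\pi u}.
\end{gather*}
The $c_m$ depend on $j$, and we set $c_m=0$ for $m>M$. Since $0\le\omega(u)\le2\min(u,1/u)$, the bound \eqref{e.upper} implies
\begin{equation}\label{e.cm}
|c_m|\le2\Lambda\min\bigl(2^{-j},\,2^j/m\bigr).
\end{equation}

\begin{lemma}\label{l.cum}
The joint moments of $\alpha_j$ of order at most $K$ do not change when all the points are shifted, within $[0,1)$, by the same multiple of $2^{-j}$. We have $\E\alpha_j(x)=0$, and for $x\in I$ and $x'\in I'$,
\begin{equation}\label{e.cov}
\E\,\alpha_j(x)\alpha_j(x')=\tfrac12\sum_mc_m^2\cos\bigl(2\pi\sqrt m\,(x_I-x_{I'})\bigr).
\end{equation}
The variance $\sigma_j^2=\frac12\sum c_m^2$ satisfies $\delta/20\le\sigma_j^2\lesssim\Lambda^2$. Finally,
\begin{equation}\label{e.high}
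\bigl|\kappa\bigl(\alpha_j(x_1),\dots,\alpha_j(x_p)\bigr)\bigr|\le\Lambda^{2p}2^{-j},\qquad3\le p\le K .
\end{equation}
In particular, every cumulant of order $1\le p\le K$ has modulus at most $\Lambda^{2p}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.model} we may replace $\alpha_j(x)$ by $\sum_{s\le M}\xi_s(x)$, where
\[
\xi_s(x)=\sum_{g\ge1}c_{g^2s}\sin\bigl(2\pi g(\theta_s+\sqrt s\,x_I)\bigr).
\]
A common shift of the points amounts to a translation of each $\theta_s$, which proves the first claim. The mean and \eqref{e.cov} follow from orthogonality. The upper bound on $\sigma_j^2$ follows from \eqref{e.cm}. The lower bound follows from \eqref{e.lower}, since $\omega\ge1/\pi$ on $[\frac12,1]$ and $2\pi^2<20$.

Splitting the sum at $g=2^j/\sqrt s$ and using \eqref{e.cm}, we find
\[
|\xi_s(x)|\le\beta_s:=\sum_g|c_{g^2s}|\le6\Lambda s^{-1/2}.
\]
Also $\E\xi_s(x)^2=\frac12\sum_gc_{g^2s}^2\le\Lambda2^{-j}\beta_s$. So for $p\ge3$,
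\[
\E|\xi_s(x)|^p\le\Lambda2^{-j}\beta_s^{p-1}\le2^{-j}(6\Lambda)^ps^{-1}.
\]
The random functions $\xi_s$ are independent, and $\sum_{s\le M}1/s\le8n$. By \eqref{e.crude}, the cumulant in \eqref{e.high} has modulus at most $8n(6K^2\Lambda)^p2^{-j}$. This proves \eqref{e.high}, because $6K^2(8n)^{1/3}\le\Lambda$ for large $n$.
\end{proof}

\section{A Short Riesz Product}\label{s.riesz}

The parameters are
\begin{equation}\label{e.param}
b=\bigl\lfloor(n/8)^{1/(d+1)}\bigr\rfloor,\qquad q=b^d,\qquad j_v=n+8bv\quad(0\le v\le q).
\end{equation}
Thus $n\le j_v\le2n$. Since $d+1\le2\log\log n$, the number $b$ exceeds any fixed power of $\log n$ once $n$ is large. It follows that
\begin{equation}\label{e.sizes}
b\ge4,\qquad q\ge\tfrac1{16}n^{d/(d+1)},\qquad\Lambda^{12}2^{-b}\le1/n .
\end{equation}

Define
\[
f_v:=\sum_{I\in\mathcal D_{j_v}}\operatorname{sgn}\bigl(\alpha_{j_v}(x_I)\bigr)h_I,\qquad
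\Psi_u:=\prod_{v=1}^u(1+f_v),\qquad\Psi_0:=1 .
\]
The product $\Psi_q$ is short in the sense that it uses one dyadic scale out of every $8b$. For each value of $\tau$, the function $\Psi_u$ is constant on the intervals of $\mathcal D_{j_u+1}$, and by induction
\begin{equation}\label{e.psi}
\int_0^1\Psi_u\,dx=1,\qquad0\le\Psi_u\le2^{u-u'}\Psi_{u'}\quad(0\le u'\le u).
\end{equation}
We have $\Psi_q=1+\sum_v\Psi_{v-1}f_v$, and $\Psi_{v-1}$ is constant on the intervals of $\mathcal D_{j_v}$. As $\E F(\tau+x)=0$, this yields the identity
\begin{equation}\label{e.pairing}
\E\int_0^1F(\tau+x)\Psi_q(x)\,dx=\sum_{v=1}^q\E\int_0^1\Psi_{v-1}|\alpha_{j_v}|\,dx .
\end{equation}

The terms on the right are nonnegative. The difficulty is that $\Psi_{v-1}$ depends on $\tau$ and lives on a very small set, on which $\alpha_{j_v}$ might be close to zero. The following Lemma excludes this. It is proved in \S\ref{s.iterate}.

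\begin{lemma}\label{l.technical}
For $1\le v\le q$ and $p=2,4$,
\[
\Bigl|\E\int_0^1\Psi_{v-1}\,\alpha_{j_v}^p\,dx-\E\alpha_{j_v}^p\Bigr|\le\Lambda^{12}2^{-b}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t.cos}]
The hypotheses also hold for $-F$, so it is enough to find $t_+$. Fix $v$, and write $\alpha=\alpha_{j_v}$ and $\sigma=\sigma_{j_v}$. By \eqref{e.mc} and \eqref{e.high}, $\E\alpha^4\le3\sigma^4+\Lambda^82^{-n}$. Let $m_p$ be the $p$th moment of $|\alpha|$ for the probability measure $\Psi_{v-1}\,dx\,d\mathbb P$. Lemma~\ref{l.technical} and \eqref{e.sizes} give $m_2\ge\sigma^2/2$ and $m_4\le4\sigma^4$ for large $n$. By H\"older's inequality,
\[
m_1\ge m_2^{3/2}m_4^{-1/2}\ge\sigma/6\ge\sqrt\delta/27 .
\]
So \eqref{e.psi} and \eqref{e.pairing} imply
\[
\E\max_{0\le x\le1}F(\tau+x)\ge q\sqrt\delta/27 .
\]
Since $|F|\le2\Lambda\sqrt M\le\sqrt H$, the event in \eqref{e.tail} contributes at most $1$ to the left side. Off that event, $[\tau,\tau+1]$ lies in the given interval. Hence that interval contains a point $t_+$ with
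\[
F(t_+)\ge q\sqrt\delta/27-1\ge\tfrac1{500}\sqrt\delta\,n^{d/(d+1)} .\qedhere
\]
\end{proof}

\section{The Gain for Two Coefficients}

In this section and the next we fix $n\le j\le2n$ and write $\alpha=\alpha_j$. We show that averaging a polynomial in $\alpha$ over many intervals of $\mathcal D_j$ makes it nearly deterministic. This plays the part that the Beck gain plays in \cite{BL}. We begin with the covariance.

\begin{lemma}\label{l.pair}
For $0\le i\le j$ and $J\in\mathcal D_i$,
\[
\frac1{|J|^2}\int_J\int_J\bigl|\E\,\alpha(x)\alpha(x')\bigr|\,dx\,dx'\lesssim\Lambda^22^{-(j-i)/2}.
\]
\end{lemma}

\begin{proof}
Let $N=2^{j-i}$ and $u_m=2^{-j}\sqrt m$. Let $\mu$ be the measure on $\mathbb R/\Z$ obtained by placing mass $c_m^2/4$ at each of $u_m$ and $-u_m$, for every $m$. We claim that each arc $[a/N,(a+1)/N]$, $0\le a<N$, has measure $\lesssim\Lambda^2/N$.

Indeed, for an integer $k\ge0$, there are at most $3(k+1)4^j/N$ integers $m$ with $u_m-k\in[a/N,(a+1)/N]$. By \eqref{e.cm} each of them has $c_m^2\lesssim\Lambda^24^{-j}(k+1)^{-4}$. Summing over $k$ bounds the mass from the points $u_m$. The points $-u_m$ are covered as well, since the family of arcs is symmetric.

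Number from left to right the $N$ intervals of $\mathcal D_j$ inside $J$. By \eqref{e.cov}, the covariance between the $a$th and the $a'$th is $\int e((a-a')u)\,d\mu(u)$. Its mean square over $a$ and $a'$ is
\[
\iint|G(u-u')|^2\,d\mu(u)\,d\mu(u'),\qquad G(u)=\frac1N\sum_{a=0}^{N-1}e(au).
\]
We have $|G(u)|\lesssim(1+N\operatorname{dist}(u,\Z))^{-1}$. By the claim, the inner integral is $\lesssim\Lambda^2/N$ and the total mass of $\mu$ is $\lesssim\Lambda^2$. So the mean square is $\lesssim\Lambda^4/N$, and Cauchy--Schwarz gives the Lemma.
\end{proof}

\section{The Gain in General}

We need a class of polynomials in $\alpha$ that is preserved by squaring, by centring and by conditional expectation.

\begin{definition}
Let $0\le i\le j$ and $p\ge1$. Let $\eta$ be a nonrandom probability measure on $[0,2^{-i})^p$, each of whose $p$ marginals is uniform. The associated \emph{pattern of level $i$ and degree $p$} is the random function
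\[
Y(x)=\Lambda^{-3p}\int\prod_{a=1}^p\alpha(y+z_a)\,d\eta(z),\qquad x\in[y,y+2^{-i})\in\mathcal D_i .
\]
The constant $1$ is the pattern of degree zero. The class $\mathcal P(i,k)$ consists of the finite linear combinations of patterns of level $i$ and degree at most $k$, with nonrandom real coefficients whose absolute values sum to at most one.
\end{definition}

For example, $\Lambda^{-3p}\alpha^p\in\mathcal P(j,p)$.

\begin{lemma}\label{l.closed}
Let $Y\in\mathcal P(i,k)$.
\begin{enumerate}
\item We have $Y^2\in\mathcal P(i,2k)$.
\item For $0\le i'\le i$ we have $\mathsf E_{i'}Y\in\mathcal P(i',k)$.
\item If $k\le K$, then $\E Y(x)$ does not depend on $x$, and $\frac12(Y-\E Y)\in\mathcal P(i,k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The product of the patterns given by $\eta$ and $\eta'$ is the pattern given by $\eta\otimes\eta'$. This proves (1).

For (2), choose a multiple of $2^{-i}$ uniformly from $[0,2^{-i'})$, independently of $z$, and add it to every coordinate of $z$. The resulting measure has uniform marginals on $[0,2^{-i'})$. Its pattern is the image under $\mathsf E_{i'}$ of the pattern given by $\eta$.

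The first part of (3) is the shift invariance in Lemma~\ref{l.cum}. By that Lemma and \eqref{e.mc}, a moment of order $p\le K$ has modulus at most $p^p\Lambda^{2p}\le\Lambda^{3p}$. So $|\E Y|\le1$, which gives the second part.
\end{proof}

\begin{lemma}[The Gain]\label{l.gain}
If $Y\in\mathcal P(i,k)$ and $2k\le K$, then for every $x$,
\[
\E\bigl(Y(x)-\E Y\bigr)^2\le2^{-(j-i)/2}.
\]
\end{lemma}

\begin{proof}
By the triangle inequality in $L^2$, we may take $Y$ to be a single pattern of degree $p\ge1$. Its variance is
\[
\Lambda^{-6p}\int\operatorname{Cov}\Bigl(\prod_{a=1}^p\alpha(y+z_a),\prod_{a=p+1}^{2p}\alpha(y+z_a)\Bigr)\,d(\eta\otimes\eta)(z).
\]
By \eqref{e.mc}, the covariance is the sum of the products $\prod_{B\in\Pi}\kappa_B$, where $\kappa_B=\kappa(\alpha(y+z_a):a\in B)$, over those partitions $\Pi$ of $\{1,\dots,2p\}$ in which some block meets both halves.

Fix such a partition and such a block $B_0$. We claim that
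\[
\int|\kappa_{B_0}|\,d(\eta\otimes\eta)\le\Lambda^{2|B_0|}2^{-(j-i)/2}.
\]
If $|B_0|\ge3$, this follows from \eqref{e.high}. If $|B_0|=2$, its two points are independent and uniform on $[y,y+2^{-i})$, and the claim follows from Lemma~\ref{l.pair}.

For every other block use $|\kappa_B|\le\Lambda^{2|B|}$. Each partition then contributes at most $\Lambda^{4p}2^{-(j-i)/2}$ to the integral. There are at most $(2p)^{2p}\le\Lambda^{2p}$ partitions, which proves the Lemma.
\end{proof}

\section{Expectations Against the Riesz Product}\label{s.iterate}

It remains to prove Lemma~\ref{l.technical}. One application of the Gain is not enough. The gap below the scale $j_v$ saves a power of $2^{-b}$, but $\Psi_{v-1}$ can be as large as $2^{q-1}$, and $q=b^d$. That saving does pay for discarding the last $b$ factors of the product. Once they are gone, the gap is $b$ times as wide, and the new saving pays for discarding $b^2$ factors. After $d$ rounds no factor is left. Each round uses Cauchy--Schwarz and doubles the degree, much as in the estimates by uniformity norms in \cite{G}.

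\begin{proof}[Proof of Lemma~\ref{l.technical}]
Fix $v$, and use the classes $\mathcal P(i,k)$ formed from $\alpha=\alpha_{j_v}$. For $0\le u<v$ put $i_u=j_u+1$. Then $\mathsf E_{i_u}\Psi_u=\Psi_u$ and $j_v-i_u=8b(v-u)-1$. For $k\le K$ define
\[
\gamma(u,k):=\sup_{Y\in\mathcal P(i_u,k)}\Bigl|\E\int_0^1\Psi_uY\,dx-\E Y\Bigr| .
\]
Since $\Psi_0=1$, we have $\gamma(0,k)=0$. We claim that for $0\le u'\le u<v$ and $2k\le K$,
\begin{equation}\label{e.rec}
\gamma(u,k)^2\le2^{u-u'}\bigl(2\cdot2^{-4b(v-u)}+4\gamma(u',2k)\bigr).
\end{equation}

Let $Y\in\mathcal P(i_u,k)$ and $Z=\frac12(Y-\E Y)$. By Lemma~\ref{l.closed}, the function $\mathsf E_{i_{u'}}(Z^2)$ belongs to $\mathcal P(i_{u'},2k)$, and its expectation is $\E Z^2$. Using Cauchy--Schwarz and \eqref{e.psi},
\begin{align*}
\Bigl|\E\int_0^1\Psi_uY\,dx-\E Y\Bigr|^2
&=4\Bigl|\E\int_0^1\Psi_uZ\,dx\Bigr|^2
\le4\,\E\int_0^1\Psi_uZ^2\,dx\\
&\le4\cdot2^{u-u'}\,\E\int_0^1\Psi_{u'}Z^2\,dx\\
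&=4\cdot2^{u-u'}\,\E\int_0^1\Psi_{u'}\,\mathsf E_{i_{u'}}(Z^2)\,dx\\
&\le2^{u-u'}\bigl(4\,\E Z^2+4\gamma(u',2k)\bigr).
\end{align*}
Lemma~\ref{l.gain} gives $4\,\E Z^2\le2^{-(j_v-i_u)/2}\le2\cdot2^{-4b(v-u)}$. This proves \eqref{e.rec}.

For $0\le h\le d$ set $u_h=\max(0,v-b^h)$. We show by downward induction on $h$ that
\begin{equation}\label{e.induct}
\gamma(u_h,2^{h+2})\le2^{-b^{h+1}} .
\end{equation}
This holds whenever $u_h=0$, and in particular for $h=d$, because $v\le q=b^d$. Suppose that $h<d$, that $u_h>0$, and that \eqref{e.induct} holds for $h+1$. Put $X=b^{h+1}$, so that $X\ge4$. Then $b(v-u_h)=X$ and $u_h-u_{h+1}\le X$. Also $2^{h+3}\le K$, so \eqref{e.rec} applies with $u=u_h$ and $u'=u_{h+1}$. As $b\ge4$, it gives
\[
\gamma(u_h,2^{h+2})^2\le2^X\bigl(2\cdot2^{-4X}+4\cdot2^{-bX}\bigr)\le6\cdot2^{-3X}\le2^{-2X}.
\]
This completes the induction.

The case $h=0$ of \eqref{e.induct} reads $\gamma(v-1,4)\le2^{-b}$. Apply it to
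\[
Y=\mathsf E_{i_{v-1}}(\Lambda^{-3p}\alpha^p)\in\mathcal P(i_{v-1},4),\qquad p=2,4 .
\]
Since $\int\Psi_{v-1}Y\,dx=\Lambda^{-3p}\int\Psi_{v-1}\alpha^p\,dx$ and $\E Y=\Lambda^{-3p}\E\alpha^p$, the Lemma follows.
\end{proof}

\begin{remark}
The shortfall from Conjecture~\ref{c.main} has two sources. The product uses only one scale in $8b$, where $b$ is about $n^{1/(d+1)}$. In addition, Lemma~\ref{l.model} restricts $n$ to about $2^{-K}\log H$, with $K=2^{d+2}$. Increasing $d$ reduces the first loss and increases the second, so no choice of parameters in this proof gives $R\log R$.
\end{remark}

\end{document}
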